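# Confined subgroups and characters of lattices on two-dimensional Euclidean buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lécureux and Witzel proved the normal subgroup theorem for uniform lattices on irreducible two-dimensional Euclidean buildings. We prove that, for every lattice on such a building, every confined subgroup has finite index, the Stuck–Zimmer theorem holds, and every character is regular or finite-dimensional. These results follow from a noncommutative Nevo–Zimmer theorem, which we prove without an ambient algebraic group.

## 1. Introduction

Throughout, $X$ is a thick, locally finite, irreducible Euclidean building of dimension two. It has type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$, and it may be exotic. A *lattice* is a subgroup $\Gamma\le\operatorname{Aut}(X)$ with finite chamber stabilizers such that
$$\sum_{c\in\Gamma\backslash \mathrm{Ch}(X)}|\Gamma_c|^{-1}<\infty .$$
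Every group acting faithfully, properly and cocompactly is a lattice, and is called *uniform*.

### Previous results

For lattices in higher-rank simple algebraic groups, Margulis's normal subgroup theorem has several strengthenings:

- rigidity of stabilizers of probability measure preserving actions, due to Stuck–Zimmer [SZ] and, over local fields, to Levit [Le];
- character rigidity, due to Bekka [Be2] and Peterson [Pe];
- a noncommutative version of the Nevo–Zimmer theorem [NZ], with applications to confined subgroups and unitary representations. This is due to Boutonnet–Houdayer [BH] and, over local fields, to Bader–Boutonnet–Houdayer [BBH].

These proofs use the ambient group, and do not apply to exotic buildings, whose automorphism groups may be discrete.

For arbitrary $X$, the best result of this kind that I know is the normal subgroup theorem for uniform lattices. It is due to Bader–Furman–Lécureux [BFL] in type $\tilde A_2$ and to Lécureux–Witzel [LW] in general. Uniform lattices also have property (T), by Oppenheim [Op], and are C\*-simple, by Ciobotaru–Le Bars (see [LLV], which proves selflessness in many cases). For a different family, Kac–Moody lattices of compact hyperbolic type, Caprace–Thom [CT] proved rigidity of invariant random subgroups.

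### New results

A *trace* on $\Gamma$ is a conjugation-invariant positive definite function with value $1$ at the identity. A *character* is an extreme trace. Let $\delta$ be the indicator function of the identity. A unitary representation is *weakly mixing* if it has no nonzero finite-dimensional subrepresentation.

**Theorem A.** *Let $\Gamma\le \operatorname{Aut}(X)$ be a lattice.*

1. *Let $P\subset\Gamma\setminus\{1\}$ be finite. If every conjugate of a subgroup $\Lambda\le\Gamma$ meets $P$, then $\Lambda$ has finite index. For each $P$ there are only finitely many such $\Lambda$.*
2. *Every ergodic measure preserving action of $\Gamma$ on a standard probability space is essentially free or has a conull finite orbit. Every minimal action on an infinite compact Hausdorff space is topologically free.*
3. *Every character of $\Gamma$ is either $\delta$ or the normalized trace of a finite-dimensional irreducible unitary representation.*
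4. *Every nonzero weakly mixing representation $\pi$ weakly contains the regular representation. The algebra $C^*_\pi(\Gamma)$ has a unique tracial state and a unique maximal ideal.*

Subgroups as in (1) are called *confined*. A nontrivial normal subgroup is confined, with $P$ a single element. So the main theorem of [LW] is the case of (1) in which $\Gamma$ is uniform and $\Lambda$ is normal. To my knowledge, all four statements are new for exotic buildings, even for uniform lattices of type $\tilde A_2$.

**Corollary.** *Let $\Gamma$ be a simple lattice, for instance one of the simple $\tilde C_2$-lattices of [TW, LW]. Then its only characters are $1$ and $\delta$, it has no proper confined subgroup, and every nonzero unitary representation without invariant vectors weakly contains the regular representation.*

Let $\Delta$ be the space of chambers at infinity, and let $\Delta_1,\Delta_2$ be the spaces of vertices at infinity of the two types. All three carry their harmonic measure classes. Write $b_k$ for the vertex of type $k$ of $b\in\Delta$. Theorem A follows from the next result.

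**Theorem B.** *Let $\Gamma$ be a type-preserving lattice acting on a von Neumann algebra $M$ with separable predual. Let $E\colon M\to L^\infty(\Delta)$ be normal, unital, positive and equivariant. If $E(M)\neq\mathbb C1$, then there are $k\in\{1,2\}$, a constant $c>0$, and an equivariant normal $*$-homomorphism $\theta\colon L^\infty(\Delta_k)\to M$, not necessarily unital, such that*
$$E(\theta(f))(b)=c\,f(b_k)\qquad\text{for all } f\in L^\infty(\Delta_k).$$

If $M^\Gamma=\mathbb C1$, then $\theta$ is unital and $c=1$. This is the form of the theorem in [BH, BBH].

Averaging along a singular direction is an idea of Margulis, also used in [NZ, BH]. The use of the Hopf argument and of projectivities on exotic buildings comes from [BCL, BFL, LW]. The deduction of Theorem A from Theorem B follows ideas of [Pe, BH, BBHP].

The main new step replaces the algebraic Gauss map of Nevo and Zimmer. We construct a random closed subset of $\Delta_i$ from central supports, and analyse it with a lemma on generalized polygons (Lemma 3.2). We use neither the factor theorem nor the ergodicity of the singular flow from [LW]. The conjecture that all exotic uniform lattices are virtually simple is not settled here.

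## 2. The space of flats

We use the complete apartment system of $X$; see [AB] for general facts on buildings. The building at infinity $\partial X$ is a thick generalized $n$-gon with $n\in\{3,4,6\}$. Thus it is a bipartite graph of diameter $n$ and girth $2n$, with all valencies at least $3$. Its apartments are its $2n$-cycles, and vertices at distance $n$ are *opposite*. Write $\operatorname{Lk}(\xi)$ for the set of neighbours of a vertex $\xi$. The spaces $\Delta,\Delta_1,\Delta_2$ are compact, metrizable and totally disconnected.

Let $\Sigma$ be the model apartment, with origin a special vertex $0$ of type $0$. Let $\tilde W$ be its group of type-preserving automorphisms and $W$ the stabilizer of $0$. Fix a sector $Q$ with tip $0$. Let $C$ be its chamber at infinity, with vertices $v_1,v_2$. We also fix:

- the wall $\ell_i$ through $0$ in direction $v_i$, and the reflection $s_i$ in it;
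- the shortest nontrivial translation $a_i\in\tilde W$ in direction $v_i$;
- a translation $g\in\tilde W$ taking $0$ into the interior of $Q$.

Let $\mathscr F$ be the space of type-preserving isometric embeddings $\iota\colon\Sigma\to X$. Type-preserving automorphisms of $X$ act on it on the left, and $\tilde W$ acts on the right.

For a vertex $o$ of type $0$, put $\mathscr F_o=\{\iota:\iota0=o\}$. For $b\in\Delta$, let $O(o,b)$ be the set of chambers $b'$ opposite $b$ such that the apartment determined by $b,b'$ contains $o$.

The following facts are essentially standard [Pa; LW, §6]. We recall the proofs.

**Lemma 2.1.** *There are a Radon measure $m$ on $\mathscr F$ and a measure class $\nu$ of full support on $\Delta$, both invariant under type-preserving automorphisms, with the following properties.*

*(a) The measure $m$ is $\tilde W$-invariant, and $m\{\iota:\iota c=c'\}=1$ for all chambers $c\subset\Sigma$ and $c'\subset X$.*

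*(b) For each $o$ there is a probability measure $\nu_o$ in the class $\nu$ such that $\iota\mapsto(\iota C,\iota(-C))$ identifies $m|_{\mathscr F_o}$ with a multiple of the restriction of $\nu_o\otimes\nu_o$ to $\{(b,b'):b'\in O(o,b)\}$.*

*(c) Let $\Sigma_0$ be the half-plane bounded by $\ell_i$ that does not contain $Q$. The conditional law of $\iota C$ given $\iota|_{\Sigma_0}$ has no atoms.*

*(d) For every $b$ there are vertices $o_N$ such that the sets $O(o_N,b)$ increase to a conull set.*

*Proof.* (a) Each panel of a given cotype $s$ lies in $q_s+1$ chambers, where $q_s\ge2$. Let $K$ be a nonempty finite convex set of chambers of $\Sigma$, and let $d\notin K$ be $s$-adjacent to a chamber of $K$. Then $K$ lies on one side of the wall between these two chambers. So each embedding of $K$ preserving Weyl distances has exactly $q_s$ extensions to $K\cup\{d\}$. Each of these extends to $\Sigma$ [AB, Theorem 5.73], uniquely on the convex hull of $K\cup\{d\}$.

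By induction, restriction of embeddings from one finite convex set to a smaller one is constant-to-one. Let $e(K)$ be the number of extensions to $K$ of an embedding of one chamber of $K$. Comparing adjacent chambers shows that $e(K)$ does not depend on that chamber. Give mass $1/e(K)$ to each cylinder set prescribing $\iota|_K$. These masses are consistent and invariant, and they define $m$.

(b) Let $\nu_o$ be the law of $\iota C$ on $\mathscr F_o$. By $W$-invariance it is also the law of $\iota(-C)$. These are the harmonic measures. They have full support. They are mutually equivalent, because $\nu_o$ and $\nu_{o'}$ are both proportional to $\nu_{o''}$ near $b$ when $o''$ lies deep in the sectors from $o$ and $o'$ to $b$.

Two sectors at $o$ with opposite germs lie in a unique apartment. So if $K\subset Q$ and $K'\subset -Q$ are finite convex sets containing the chambers at the tips, embeddings of $\operatorname{conv}(K\cup K')$ based at $o$ correspond to pairs of embeddings of $K$ and $K'$ with opposite germs at $o$. All these have the same mass, which proves (b).

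(c) Let $\Sigma_0\subset\Sigma_1\subset\cdots$ be the successive half-planes bounded by walls parallel to $\ell_i$. Choose a chamber $d_r\subset Q$ outside $\Sigma_r$ with a panel on $\partial\Sigma_r$. Given $\iota|_{\Sigma_r}$, the chamber $\iota d_r$ is uniformly distributed over at least two possibilities. Since $\iota0$ and $\iota C$ determine every $\iota d_r$, (c) follows.

(d) If $\iota C$ is not opposite $b$, then for some $i$ it is the projection of $b$ to the panel $\iota v_i$. By (c), this is a null event. Now choose $\iota$ with $\iota C=b$ and put $o_N=\iota g^N0$. The sets $O(o_N,b)$ increase to the set of all chambers opposite $b$. ∎

We also write $\nu$ for the image class on $\Delta_i$. By (b) and (d), a property of $(\iota C,\iota(-C))$ holds $m$-almost everywhere if and only if it holds $\nu\otimes\nu$-almost everywhere. By (d), each vertex at infinity is opposite almost every vertex of the appropriate type.

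## 3. Projectivities

We recall the panel trees; see [LW, §2]. Let $\xi$ be a vertex at infinity. The rays towards $\xi$, modulo having a common subray, form a thick locally finite tree. Its vertices are the classes of rays contained in walls, and its ends are identified with $\operatorname{Lk}(\xi)$. We write $T_\xi$ for this tree and for its vertex set.

If $\zeta$ is opposite $\xi$, each class in $T_\zeta$ is represented by a unique line from $\zeta$ to $\xi$. This gives an isomorphism $[\xi,\zeta]\colon T_\zeta\to T_\xi$ with inverse $[\zeta,\xi]$. On ends, it sends $y\in\operatorname{Lk}(\zeta)$ to the unique neighbour of $\xi$ at distance $n-2$ from $y$. We write $[\zeta',\xi,\zeta]=[\zeta',\xi]\circ[\xi,\zeta]$, and similarly for longer chains.

**Lemma 3.1.** *Fix $\zeta,\zeta'$ and $t\in T_\zeta$. The set of $\xi$ opposite both $\zeta$ and $\zeta'$ is open, and $\xi\mapsto[\zeta',\xi,\zeta]t$ is locally constant on it.*

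*Proof.* Put $t'=[\zeta',\xi,\zeta]t$. The lines to $\xi$ representing $t$ and $t'$ share a ray $[x,\xi)$. For $\xi'$ near $\xi$, the ray $[x,\xi')$ shares a nontrivial initial segment with $[x,\xi)$. Replace $[x,\xi)$ by $[x,\xi')$ in both lines. The results are local geodesics, hence geodesics. They show that $\xi'$ is opposite $\zeta$ and $\zeta'$, and that $[\zeta',\xi',\zeta]t=t'$. ∎

**Lemma 3.2.** *Let $S\subset\Delta_i$ be a set that is not contained in $\operatorname{Lk}(y)$ for any vertex $y$, and let $\xi\in S$. Let $\Pi\le\operatorname{Aut}(T_\xi)$ be generated by the maps*
$$[\xi,\zeta',\xi',\zeta,\xi],\qquad \xi'\in S,\quad \zeta,\zeta'\text{ opposite both }\xi\text{ and }\xi'.$$
*Then $\Pi$ is $2$-transitive on $\operatorname{Lk}(\xi)$. Any two vertices of $T_\xi$ at even distance are exchanged by an element of $\Pi$.*

*Proof.* Because the girth is $2n$, two distinct non-backtracking paths with the same endpoints have total length at least $2n$. In case of equality they form an apartment.

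**Claim.** *Let $\xi=\eta_0,\dots,\eta_{2k}=\xi'$ be a geodesic, with $2\le 2k\le n$. Let $y\in\operatorname{Lk}(\xi)\setminus\{\eta_1\}$ and $y'\in\operatorname{Lk}(\xi')\setminus\{\eta_{2k-1}\}$. Then there is $\zeta$, opposite both $\xi$ and $\xi'$, such that $[\xi',\zeta,\xi]$ maps $\eta_1$ to $\eta_{2k-1}$ and $y$ to $y'$.*

It suffices to find apartments
$$A\supset(y,\eta_0,\dots,\eta_k),\qquad A'\supset(y',\eta_{2k},\dots,\eta_k)$$
that continue beyond $\eta_k$ along a common path $\eta_k=\omega_0,\omega_1,\dots,\omega_{n-k+1}$. Indeed, $\zeta=\omega_{n-k}$ is then opposite $\xi$ in $A$ and opposite $\xi'$ in $A'$. Both $\eta_1$ and $\eta_{2k-1}$ correspond to the neighbour $\omega_{n-k-1}$ of $\zeta$. Both $y$ and $y'$ correspond to $\omega_{n-k+1}$.

Suppose first that the path $y,\eta_0,\dots,\eta_{2k},y'$ lies in an apartment $B$. Let $\omega$ be opposite $\eta_k$ in $B$. By thickness there is a third geodesic from $\eta_k$ to $\omega$. Its unions with the two halves of $B$ are the required apartments. This covers the case $2k<n$, since every non-backtracking path of length at most $n+1$ lies in an apartment. It also covers the case where $2k=n$ and $d(y,y')=n-2$.

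In the remaining case, $2k=n\ge4$ and $y,y'$ are opposite. Each neighbour of $y$ or of $y'$ lies on exactly one geodesic between them. By thickness, we can choose such a geodesic avoiding $\xi$ and $\xi'$. Let $\omega$ be its midpoint. We obtain two non-backtracking paths of length $n+1$ from $\eta_k$ to $\omega$, one through $\xi,y$ and one through $\xi',y'$. By parity and girth, $d(\eta_k,\omega)=n-1$. The geodesic from $\eta_k$ to $\omega$ therefore forms an apartment with each of these paths. Since $n-1\ge n-k+1$, the Claim follows.

Now take $\xi'\in S\setminus\{\xi\}$ and a geodesic as in the Claim. Apply the Claim to two choices of $y$ and the same $y'$. It shows that the stabilizer of $\eta_1$ in $\Pi$ is transitive on $\operatorname{Lk}(\xi)\setminus\{\eta_1\}$. For $2$-transitivity, it remains to show that $\Pi$ moves $\eta_1$.

If some geodesic from $\xi$ to a point of $S$ begins with a different neighbour, then the stabilizer of that neighbour moves $\eta_1$.

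Otherwise all these geodesics begin with $\eta_1$, so no point of $S$ is opposite $\xi$. Since $S\not\subset\operatorname{Lk}(\eta_1)$, we may choose $\xi'$ with $4\le2k<n$. This forces $n=6$ and $k=2$. By Lemma 2.1(d), there is $\zeta$ opposite $\eta_0,\eta_2,\eta_4$. Then
$$[\zeta,\xi]\eta_1=[\zeta,\eta_2]\eta_1\neq[\zeta,\eta_2]\eta_3=[\zeta,\xi']\eta_3 .$$
So $[\xi',\zeta,\xi]\eta_1\ne\eta_3$. The Claim gives $\zeta'$ with $[\xi',\zeta',\xi]\eta_1=\eta_3$. Thus $[\xi,\zeta',\xi',\zeta,\xi]$ moves $\eta_1$.

For the last assertion we use [BM, Lemma 3.1.1]: if a closed group of automorphisms of a thick locally finite tree is $2$-transitive on ends, then each vertex stabilizer is transitive on every sphere about that vertex. Such a group is also transitive on each class of the bipartition. Hence it maps $(p,q)$ to $(q,p)$ whenever $d(p,q)$ is even. Finally, $\Pi$ and its closure have the same orbits on pairs of vertices. ∎

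## 4. Consequences of finite covolume

In Sections 4 and 5, $\Gamma$ is a type-preserving lattice.

Fix a chamber $c_0\subset\Sigma$ and representatives for $\Gamma\backslash\mathrm{Ch}(X)$. Put $\chi(\iota)=|\Gamma_{\iota c_0}|^{-1}$ if $\iota c_0$ is a representative, and $\chi(\iota)=0$ otherwise. Then $\chi$ is integrable and $\sum_\gamma\chi(\gamma\iota)=1$. For $\Gamma$-invariant $h$, set
$$\int_{\Gamma\backslash\mathscr F}h=\int_{\mathscr F}\chi h\,dm .$$
Any other nonnegative function whose translates sum to $1$ gives the same integral. So this is a finite $\tilde W$-invariant measure on $\Gamma\backslash\mathscr F$. In particular, for a measurable real $\Gamma$-invariant function $h$ and $w\in\tilde W$,
$$h(\iota w)\ge h(\iota)\ \text{a.e.}\quad\Longrightarrow\quad h(\iota w)=h(\iota)\ \text{a.e.}\tag{1}$$

**Lemma 4.1 (Hopf argument).** *Let $w\in\{a_1,a_2,g\}$, and let $\mathcal A_N$ be the $\sigma$-algebra generated by $\iota|_{w^{-N}Q}$. Let $\Phi$ be a bounded, $w$-invariant, $\bigvee_N\mathcal A_N$-measurable map from $\mathscr F$ to a separable Hilbert space. If $V=\|\Phi-\mathbb E(\Phi\mid\mathcal A_0)\|$ is $\Gamma$-invariant, then $V=0$ almost everywhere.*

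*Proof.* The $\mathcal A_N$ increase. By invariance of $m$ and $\Phi$,
$$V(\iota w^{-N})=\|\Phi-\mathbb E(\Phi\mid\mathcal A_N)\|(\iota).$$
This tends to $0$ almost everywhere, by martingale convergence on each $\mathscr F_o$. Its integral over $\Gamma\backslash\mathscr F$ does not depend on $N$, so it is $0$ by dominated convergence. ∎

As a first application, take $w=g$ and $\Phi(\iota)=h(\iota(-C))$, where $h\in L^\infty(\Delta)^\Gamma$. By Lemma 2.1(b), for almost every $b$ the function $h$ is essentially constant on every $O(o,b)$. By Lemma 2.1(d) it is constant. So **$\Gamma$ is ergodic on $\Delta$**.

**Lemma 4.2.** *Each $\gamma\in\Gamma\setminus\{1\}$ has a null fixed set in $\Delta_1$ and in $\Delta_2$. In any lattice, type-preserving or not, all nontrivial conjugacy classes are infinite.*

*Proof.* First, an automorphism fixing almost every vertex at infinity of one type is trivial. By continuity it fixes all vertices of that type, and hence all of $\partial X$. It therefore preserves every apartment. By thickness it preserves every half-apartment, and hence every chamber.

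For $r\in\mathbb N$, consider the finite set
$$D_r(\iota)=\{\gamma\in\Gamma:\gamma\iota v_i=\iota v_i,\ d(\gamma\iota0,\iota0)\le r\}.$$
The displacement of an isometry is non-increasing along a ray whose endpoint it fixes. So $D_r(\iota)\subset D_r(\iota a_i)$, with equality almost everywhere by (1). Thus, for almost every $\iota$, each $\gamma$ fixing $\iota v_i$ has bounded displacement on $\iota\ell_i$, and so fixes $\iota(-v_i)$. If $\gamma$ fixes a set of positive measure in $\Delta_i$, it therefore fixes almost every vertex of the opposite type. Hence $\gamma=1$.

If an element $\gamma$ of a lattice has finite conjugacy class, it is centralized by a type-preserving lattice $\Lambda$. The function $d(\gamma\iota0,\iota0)$ is $\Lambda$-invariant. By Poincaré recurrence for $a_1$, for almost every $\iota$ the displacement of $\gamma$ does not tend to infinity along the ray $[\iota0,\iota v_1)$. So $\gamma$ fixes $\iota v_1$, and again $\gamma=1$. ∎

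For fixed $i$, let $p_0(\iota)\in T_{\iota v_i}$ be the class of the ray $[\iota0,\iota v_i)$.

**Lemma 4.3.** *Let $\{i,j\}=\{1,2\}$. Let $b\mapsto\beta_b$ be an equivariant measurable family of measures on $\Delta_j$, of mass at most $1$, with $\beta_b$ concentrated on $\operatorname{Lk}(b_i)$. Then $\beta_b$ is concentrated on $\{b_j\}$ for almost every $b$.*

*Proof.* The flat $\iota$ determines a line in $T_{\iota v_i}$ with ends $\iota v_j$ and $\iota s_iv_j$. The vertices $p_0(\iota g^N)$, $N\in\mathbb Z$, move along this line towards $\iota v_j$.

Let $Y(\iota)$ be the set of ends $y\neq\iota v_j$ such that the line from $y$ to $\iota v_j$ passes through $p_0(\iota)$. The sets $Y(\iota g^N)$ increase with $N$. Their union is $\operatorname{Lk}(\iota v_i)\setminus\{\iota v_j\}$ and their intersection is $\{\iota s_iv_j\}$. Applying (1) to $\beta_{\iota C}(Y(\iota))$ gives
$$\beta_{\iota C}\big(\operatorname{Lk}(\iota v_i)\setminus\{\iota v_j\}\big)=\beta_{\iota C}(\{\iota s_iv_j\})\quad\text{a.e.}$$
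After replacing $\iota$ by $\iota s_i$, the right side becomes $\beta_{\iota s_iC}(\{\iota v_j\})$. The measure $\beta_{\iota s_iC}$ depends only on $\iota|_{\Sigma_0}$ and has countably many atoms. So this vanishes almost everywhere by Lemma 2.1(c). ∎

## 5. Proof of Theorem B

Fix $i$, and let $\Delta'$ be the space of vertices of the type opposite to $i$. Every vertex of $T_\zeta$ is represented by a ray from a vertex of $X$. Thus
$$\mathcal T^r=\{(\zeta,t):\zeta\in\Delta',\ t\in T_\zeta^r\}$$
is a standard Borel space with countable fibres over $\Delta'$. We give it the measure class defined by $\nu$ and counting measure on the fibres.

A *field of rank $r$* is a $\Gamma$-invariant element of $L^\infty(\mathcal T^r)\bar\otimes M$. Equivalently, it is a bounded measurable map $F\colon\mathcal T^r\to M$ with $F(\gamma\zeta,\gamma t)=\gamma F(\zeta,t)$ almost everywhere.

The expression $E(F(\zeta,t))(b)$ is defined for almost every $(\zeta,b)$ and all $t$. Whenever we evaluate such expressions along flats, Lemma 2.1(b) provides the required absolute continuity.

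Call a field $F$ of rank two *symmetric in mean* if
$$E(F(\zeta;p,q))=E(F(\zeta;q,p))$$
for almost every $\zeta$ and all $p,q\in T_\zeta$ at even distance.

### Step 1. Producing an asymmetric field

**Lemma 5.1.** *Suppose that, for both values of $i$, every self-adjoint field of rank two is symmetric in mean. Then $E(M)=\mathbb C1$.*

*Proof.* Fix $i$ and write $a=a_i$, $s=s_i$. Let $x\in M$ be self-adjoint. Let $Z\subset\mathscr F$ be a cylinder set prescribing $\iota$ on a nonempty finite set $K$ of chambers. Put
$$f(\iota)=\sum_{\gamma\in\Gamma}1_Z(\gamma^{-1}\iota)\,\gamma x,\qquad f_N(\iota)=\frac1N\sum_{l=0}^{N-1}f(\iota a^{-l}).$$
The function $f$ is equivariant and depends only on $\iota|_K$. It is bounded, because the number of nonzero terms is at most the order of one fixed chamber stabilizer.

Choose an $s$-invariant strip $B\supset K$ bounded by two walls parallel to $\ell_i$. For $\iota\in\mathscr F$, these walls define vertices $p,q$ at even distance in $T_\zeta$, where $\zeta=\iota(-v_i)$. Put $\sigma(\iota)=(\zeta;p,q)$. Then $\sigma(\iota s)=(\zeta;q,p)$.

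Suppose $\sigma(\iota)=\sigma(\iota')$. Corresponding boundary lines of $\iota B$ and $\iota'B$ share rays towards $\zeta$. By convexity, the two strips share a half-strip. The transition map on it preserves types, each boundary line, and the direction of $\zeta$. So it is a power of $a$. It follows that
$$\|f_N(\iota)-f_N(\iota')\|\longrightarrow0.\tag{2}$$

Choose a measurable section of $\sigma$ over its image. Let $F_N$ be the composite of $f_N$ with this section, extended by zero to $\mathcal T^2$. Let $F$ be the weak-$*$ limit of a subsequence of $(F_N)$. By (2) and bounded convergence, $F$ is $\Gamma$-invariant. So it is a self-adjoint field.

Consider
$$I_N=\int_{\Gamma\backslash\mathscr F}E\big(f_N(\iota)-f_N(\iota s)\big)(\iota C).$$
The translation $a$ preserves the measure, fixes $C$ and commutes with $s$. Hence $I_N=I_1$. By (2), $I_N-L(F_N)\to0$, where
$$L(G)=\int_{\mathscr F}\chi(\iota)\,E\big(G(\sigma(\iota))-G(\sigma(\iota s))\big)(\iota C)\,dm(\iota).$$
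The law of $(\sigma(\iota),\iota C)$ under $\chi m$ is absolutely continuous on $\mathcal T^2\times\Delta$. Since $E$ is normal, $L$ is a normal functional. Therefore $I_1=L(F)$, which is $0$ by hypothesis.

Substitute $\iota s$ for $\iota$ in the second term of $I_1$, and unfold the sum over $\Gamma$. This gives
$$\int_Z\big(E(x)(\iota C)-E(x)(\iota sC)\big)\,dm(\iota)=0 .$$
As $Z$ is arbitrary, $E(x)(\iota C)=E(x)(\iota s_iC)$ almost everywhere, for both $i$. Since $s_1,s_2$ generate $W$, we get $E(x)(\iota C)=E(x)(\iota(-C))$ almost everywhere. So $E(x)(b)=E(x)(b')$ for almost every pair $(b,b')$. ∎

### Step 2. Relations at a boundary point

**Lemma 5.2.** *Let $F$ be a field of rank $r$. For almost every $(b,\zeta,\zeta')$ and every $t\in T_\xi^r$, where $\xi=b_i$,*
$$E\Big(\big|F(\zeta,[\zeta,\xi]t)-F(\zeta',[\zeta',\xi]t)\big|^2\Big)(b)=0 .$$
*Here $|x|^2=x^*x$.*

*Proof.* Disintegrate the Stinespring construction for $E$ over $\Delta$. This gives a linear map $M\to L^\infty(\Delta;\ell^2)$, $x\mapsto\hat x$, such that
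$$\langle\hat x(b),\hat y(b)\rangle=E(y^*x)(b).$$
On bounded sets it is continuous from the strong topology to $L^2$. So we can choose a jointly measurable version of the vector
$$\Psi(b,\zeta,t)=\widehat{F(\zeta,[\zeta,\xi]t)}(b).$$

Fix $R\in\mathbb N$, and let $B_R(\iota)$ be the ball of radius $R$ about $p_0(\iota)$ in $T_{\iota v_i}$. Define
$$\Phi(\iota)=\big(\Psi(\iota C,\iota(-v_i),t)\big)_{t\in B_R(\iota)^r}.$$
We enumerate the finite index set in a Borel way depending only on $(\iota v_i,p_0(\iota))$. Then $\Phi$ is bounded and $a_i$-invariant. It depends only on the restriction of $\iota$ to the half-plane $\bigcup_Na_i^{-N}Q$.

The function $\|\Phi-\mathbb E(\Phi\mid\mathcal A_0)\|^2$ at $\iota$ is the average of
$$\langle\Phi(\iota)-\Phi(\iota'),\Phi(\iota)-\Phi(\iota'')\rangle$$
over independent $\iota',\iota''$ agreeing with $\iota$ on $Q$. These inner products are sums of values of $E$ at the single chamber $\iota C$, and do not depend on the enumeration. They are $\Gamma$-invariant because $E$ and $F$ are equivariant.

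By Lemma 4.1, $\Phi$ is $\mathcal A_0$-measurable. On $\mathscr F_o$, this means that it is a function of $\iota C$. Since $R$ is arbitrary, Lemma 2.1(b) gives the following for almost every $b$ and all $o,t$: the vector $\Psi(b,\zeta,t)$ is essentially constant as $\zeta$ runs over the vertices in $\Delta'$ of the chambers in $O(o,b)$. By Lemma 2.1(d), it is essentially independent of $\zeta$. ∎

### Step 3. Two-sided relations

From now on assume $E(M)\ne\mathbb C1$. By Lemma 5.1, we can fix $i$ and a self-adjoint field $F$ of rank two that is not symmetric in mean. Let $\mathcal N\subset M$ be the unital von Neumann algebra generated by the essential range of $F$, taken in the weak-$*$ topology. It is $\Gamma$-invariant.

For a clopen set $U\subset\Delta_i$, let $z_U$ be the smallest central projection of $\mathcal N$ such that $E(z_U)(b)=1$ for almost every $b$ with $b_i\in U$. Equivalently, $\mathcal N(1-z_U)$ is the kernel of the GNS representation of the functional
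$$\varphi_U(x)=\int_{\{b:\,b_i\in U\}}E(x)\,d\nu_o\qquad(x\in\mathcal N).$$
Put $z=z_{\Delta_i}$. From the definition,
$$z_\emptyset=0,\qquad z_{U\cup V}=z_U\vee z_V,\qquad z_{\gamma U}=\gamma z_U.\tag{3}$$

Let $\zeta_1,\zeta_2,\dots$ be independent random points of $\Delta'$, with a common law in the class $\nu$.

**Lemma 5.3.** *Almost surely the following holds for all $j,l$, all $t\in T_{\zeta_j}^2$ and $t'\in T_{\zeta_l}^2$, and all clopen $U$. If every $\xi\in U$ is opposite $\zeta_j$ and $\zeta_l$ and satisfies $[\zeta_l,\xi,\zeta_j]t=t'$, then*
$$z_U\big(F(\zeta_j,t)-F(\zeta_l,t')\big)=0 .$$

*Proof.* Almost surely the countably many elements $F(\zeta_j,t)$ form a dense subset of the essential range. So the separable unital C\*-algebra $A$ that they generate is weakly dense in $\mathcal N$. Choose states $\varphi_b$ on $A$ such that $\varphi_b(x)=E(x)(b)$ almost everywhere for each $x\in A$. Let
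$$J_b=\{x\in A:\varphi_b(x^*x)=0\}.$$
This is a left ideal.

For almost every $b$, the vertex $\xi=b_i$ is opposite all the $\zeta_j$. For $u\in T_\xi^2$ put $F_j(u)=F(\zeta_j,[\zeta_j,\xi]u)$. These elements are exactly the generators of $A$.

For each $r$, the product $F(\zeta,t_1)\cdots F(\zeta,t_r)$ is a field of rank $2r$. By Lemma 5.2 and Fubini, almost surely and for almost every $b$,
$$F_j(u_1)\cdots F_j(u_r)\equiv F_l(u_1)\cdots F_l(u_r)\pmod{J_b}\tag{4}$$
for all $j,l,r$ and $u_1,\dots,u_r$.

It follows that the class of $F_{j_1}(u_1)\cdots F_{j_r}(u_r)$ modulo $J_b$ does not depend on $j_1,\dots,j_r$. Indeed, by induction on $r$ and because $J_b$ is a left ideal, we may replace $j_2,\dots,j_r$ by $j_1$. Then (4) applies.

In particular, $(F_j(u)-F_l(u))y\in J_b$ for every polynomial $y$ in the generators. Let $x=F(\zeta_j,t)-F(\zeta_l,t')$ be as in the statement. When $b_i\in U$, it has the form $F_j(u)-F_l(u)$. Hence $\varphi_U(|xy|^2)=0$ for all such $y$. These $y$ are dense in the GNS space of $\varphi_U$, so $z_Ux=0$. ∎

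### Step 4. A random closed set

Let $\mathcal K$ be the compact metrizable space of nonempty closed subsets of $\Delta_i$. By (3) and compactness, each character $\omega$ of the commutative C\*-algebra generated by the $z_U$ determines a unique $S\in\mathcal K$ such that
$$\omega(z_U)=1\iff S\cap U\ne\emptyset .$$
Explicitly, $S$ is the complement of the union of all $U$ with $\omega(z_U)=0$. The spectral theorem now gives a projection-valued measure $\mathbf P$ on $\mathcal K$, with values in the centre of $\mathcal N$, such that
$$\mathbf P(\mathcal K)=z,\qquad \mathbf P\{S:S\cap U\neq\emptyset\}=z_U .$$
These identities determine $\mathbf P$, so it is equivariant.

Let $\mathcal K'$ be the set of singletons. Let $\mathcal K''$ consist of the sets with at least two points that lie in some $\operatorname{Lk}(y)$. Both are invariant Borel sets.

**Lemma 5.4.** $\mathbf P(\mathcal K'\cup\mathcal K'')\ne0$.

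*Proof.* Suppose not. Almost every sequence $(\zeta_j)$ has three properties:

- it satisfies Lemma 5.3;
- it is dense in $\Delta'$;
- for $\mathbf P$-almost every $S$, the vertex $\zeta_1$ is opposite some point of $S$.

The last property follows from Lemma 2.1(d) and Fubini, since $\mathbf P$ has the same null sets as a finite scalar measure.

Fix such a sequence, and fix $S\notin\mathcal K'\cup\mathcal K''$ containing a point opposite $\zeta_1$. For $x,x'\in\mathcal N$, write $x\approx x'$ if
$$(x-x')z_{U_1}\cdots z_{U_r}=0$$
for some clopen sets $U_1,\dots,U_r$ that each meet $S$. This is an equivalence relation.

For $\xi\in S$ and $t\in T_\xi^2$, choose $\zeta_j$ opposite $\xi$, and let $G_\xi(t)$ be the class of $F(\zeta_j,[\zeta_j,\xi]t)$. By Lemmas 3.1 and 5.3, this class does not depend on $j$. Thus, for $\xi,\xi'\in S$,
$$G_{\xi'}([\xi',\zeta,\xi]t)=G_\xi(t)$$
whenever $\zeta$ is one of the $\zeta_j$ and is opposite both $\xi$ and $\xi'$. By density and Lemma 3.1, the identity holds for every $\zeta$ opposite both.

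So $G_\xi$ is invariant under the group $\Pi$ of Lemma 3.2. By that lemma, $G_\xi(p,q)=G_\xi(q,p)$ when $d(p,q)$ is even. Taking $\xi$ opposite $\zeta_1$, we obtain
$$x:=F(\zeta_1;p,q)-F(\zeta_1;q,p)\approx0$$
for all $p,q\in T_{\zeta_1}$ at even distance.

Now fix $p,q$ and let $S$ vary. Consider the sets $\{S:S\text{ meets each of }U_1,\dots,U_r\}$ for which $xz_{U_1}\cdots z_{U_r}=0$. There are countably many, and they cover $\mathbf P$-almost all of $\mathcal K$. Hence $xz=0$. Since $E(1-z)=0$, the Cauchy–Schwarz inequality gives $E(x)=0$.

This holds for almost every $\zeta_1$. So $F$ is symmetric in mean, a contradiction. ∎

### Step 5. The homomorphism

Choose $\mathcal L\in\{\mathcal K',\mathcal K''\}$ with $\mathbf P(\mathcal L)\neq0$. We define an equivariant Borel map $y\colon\mathcal L\to\Delta_k$.

- If $\mathcal L=\mathcal K'$, put $k=i$ and let $y(S)$ be the point of $S$.
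- If $\mathcal L=\mathcal K''$, let $k$ be the other type and let $y(S)$ be the vertex with $S\subset\operatorname{Lk}(y(S))$. It is unique because $n\ge3$.

For a bounded Borel function $f$ on $\Delta_k$, put
$$\theta(f)=\int_{\mathcal L}f(y(S))\,d\mathbf P(S).$$
This is an equivariant $*$-homomorphism.

Since $E$ is normal and $E(z)=1$, there is an equivariant measurable family of probability measures $\lambda_b$ on $\mathcal K$ with $E(\mathbf P(Y))(b)=\lambda_b(Y)$ for Borel sets $Y$. If $b_i\in U$, then $\lambda_b$-almost every $S$ meets $U$. As $S$ is closed, $b_i\in S$ for $\lambda_b$-almost every $S$.

Consequently $y(S)=b_k$ for $\lambda_b$-almost every $S\in\mathcal L$. This is immediate for $\mathcal K'$. For $\mathcal K''$, apply Lemma 4.3 to $\beta_b=y_*(\lambda_b|_{\mathcal L})$.

By ergodicity, $c=\lambda_b(\mathcal L)$ is essentially constant. So $E(\theta(f))(b)=c\,f(b_k)$.

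By minimality of $z$, the map $E$ vanishes on no nonzero central projection of $\mathcal N$ below $z$. Hence $c>0$, and $\theta$ vanishes on indicators of null sets. So $\theta$ defines a normal $*$-homomorphism on $L^\infty(\Delta_k)$. This proves Theorem B. ∎

## 6. Proof of Theorem A

Until Proposition 6.6, $\Gamma$ is type-preserving.

### Amenability and property (T)

The next lemma is the well-known amenability of the boundary action.

**Lemma 6.1.** *There are Borel maps $\mu_N\colon\Delta\to\operatorname{Prob}(\Gamma)$ with $\|\mu_N(\gamma b)-\gamma\mu_N(b)\|_1\to0$ for all $\gamma$ and $b$.*

*Proof.* Take the uniform measure on the type $0$ vertices within distance $N$ of $o$ in the sector from $o$ to $b$. Two sectors towards $b$ share a subsector. So changing $o$ changes this measure by $O(1/N)$ in $\ell^1$. Now compose with an equivariant map from vertices to $\operatorname{Prob}(\Gamma)$, which exists because stabilizers are finite. ∎

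For uniform lattices, the next lemma is Oppenheim's theorem [Op]. We adapt the underlying angle argument, which goes back to Dymara–Januszkiewicz and Kassabov.

**Lemma 6.2.** *$\Gamma$ has property (T).*

*Proof.* Let $(\pi,\mathcal H)$ be a unitary representation without nonzero invariant vectors. Consider the Hilbert space of equivariant maps $f\colon\mathrm{Ch}(X)\to\mathcal H$ with
$$\|f\|^2=\sum_{c\in\Gamma\backslash\mathrm{Ch}(X)}\frac{\|f(c)\|^2}{|\Gamma_c|}<\infty.$$
Let $D_s$ be the identity minus averaging over $s$-panels. It is an orthogonal projection.

A residue of type $\{s,t\}$ is a finite generalized $m_{st}$-gon, with parameters $q,q'\ge2$. Let $\lambda_{st}$ be the second eigenvalue of the simple random walk on its incidence graph. By Feit–Higman [FH], $\lambda_{st}=0$ if $m_{st}=2$, and otherwise
$$\lambda_{st}^2=\frac{q+q'+2\sqrt{qq'}\cos(2\pi/m_{st})}{(q+1)(q'+1)},$$
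with $q=q'$ if $m_{st}=3$. For $m_{st}=3,4,6$ this is at most $2/9,\,4/9,\,6/9$ respectively. So $\lambda_{st}\le\kappa\cos(\pi/m_{st})$, where $\kappa=\sqrt8/3<1$.

On each residue, the nonzero spectrum of $D_s+D_t$ is at least $1-\lambda_{st}$. Sum over orbits of residues, weighted by the inverse orders of their stabilizers. This gives
$$D_sD_t+D_tD_s\ge-\kappa\cos(\pi/m_{st})(D_s+D_t).$$
The side lengths $l_s$ of a chamber satisfy $l_s=\sum_{t\ne s}l_t\cos(\pi/m_{st})$. Hence $D=\sum_sl_sD_s$ satisfies
$$D^2\ge(1-\kappa)\sum_sl_s^2D_s\ge\varepsilon D$$
for some $\varepsilon>0$. An element of $\ker D$ is constant with invariant value, so it is zero. Thus $D\ge\varepsilon$.

Suppose $\pi$ has almost invariant unit vectors $w_N$. Let $f_N(c)$ be the average of $\pi(\gamma)w_N$ over the finitely many $\gamma$ taking the representative of $\Gamma c$ to $c$. Then $f_N$ is equivariant, $\|f_N(c)\|\le1$, and $\|f_N(c)-w_N\|\to0$ for each $c$. By dominated convergence, $\|f_N\|^2$ tends to the covolume and $\|Df_N\|\to0$. This contradicts $D\ge\varepsilon$. ∎

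In particular, every lattice is finitely generated. We will use the following standard consequence of property (T).

> $(*)$ If $\pi$ is weakly mixing, then it weakly contains no finite-dimensional representation, and $B(\mathcal H_\pi)$ has no $\operatorname{Ad}\pi$-invariant state.

Indeed, either would give almost invariant vectors in $\pi\otimes\bar\pi$; for the invariant state this is Bekka's theorem [Be1, Theorem 5.1]. Property (T) would then give an invariant vector in $\pi\otimes\bar\pi$, and so a finite-dimensional subrepresentation of $\pi$.

### Positive definite functions

**Lemma 6.3.** *In Theorem B, suppose $\Gamma$ acts by $\operatorname{Ad}u_\gamma$ for a unitary representation $u\colon\Gamma\to M$, and that $E(M)\ne\mathbb C1$. Then there is $c\in(0,1]$ such that $\gamma\mapsto E(u_\gamma)(b)-c\,\delta(\gamma)$ is positive definite for almost every $b$.*

*Proof.* Take $\theta,k,c$ from Theorem B. The projection $e=\theta(1)$ commutes with $u(\Gamma)$, and $E(e)=c$.

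Let $\gamma\ne1$, and let $U\subset\Delta_k$ be clopen with $\gamma U\cap U=\emptyset$. Then
$$u_\gamma e=u_\gamma\theta(1_{\Delta_k\setminus U})+\theta(1_{\gamma U})u_\gamma .$$
By Cauchy–Schwarz, the image under $E$ of each term on the right vanishes on $\{b:b_k\in U\}$. By Lemma 4.2, these countably many sets $U$ cover almost all of $\Delta_k$. So $E(u_\gamma e)=0$.

Thus $E(u_\gamma)-c\,\delta(\gamma)=E(u_\gamma(1-e))$ for all $\gamma$. This is positive definite. ∎

Let $\mathcal P$ be the compact convex set of normalized positive definite functions on $\Gamma$, with the conjugation action.

**Proposition 6.4.** *Every equivariant measurable map $\Delta\to\mathcal P$ is essentially constant. Every nonempty closed convex invariant subset of $\mathcal P$ contains a trace.*

*Proof.* The equivariant maps, modulo null sets, form a weak-$*$ compact convex set. By Krein–Milman, it suffices to treat an extreme point $b\mapsto\varphi_b$.

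Let $u$ be the direct integral of the GNS representations of the $\varphi_b$, with cyclic vectors $\Omega_b$. Put $M=u(\Gamma)''$ and $E(x)(b)=\langle x_b\Omega_b,\Omega_b\rangle$. The normal map $E$ is equivariant on the span of $u(\Gamma)$, and hence on $M$.

If $E(M)=\mathbb C1$, then $\varphi_b$ is constant. Otherwise Lemma 6.3 gives $\varphi_b=c\delta+(1-c)\varphi'_b$, where $\varphi'$ is another equivariant map to $\mathcal P$. Extremality then gives $\varphi_b=\delta$.

Now let $\mathcal C\subset\mathcal P$ be closed, convex and invariant, and let $\varphi\in\mathcal C$. By Lemma 6.1, any weak-$*$ cluster point of the maps
$$b\mapsto\sum_\gamma\mu_N(b)(\gamma)\,\gamma\varphi$$
is an equivariant map $\Delta\to\mathcal C$. Its constant value is a trace. ∎

**Proposition 6.5.** *Every character $\tau\ne\delta$ of $\Gamma$ is the normalized trace of a finite-dimensional irreducible representation.*

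*Proof.* Let $\pi$ and $\rho$ be the commuting left and right representations on the GNS space $(\mathcal H,\Omega)$ of $\tau$. They satisfy $\pi(\gamma)\rho(\gamma)\Omega=\Omega$. Following Peterson [Pe], put
$$M=\{x\in L^\infty(\Delta;B(\mathcal H)):x(\gamma b)=\rho(\gamma)x(b)\rho(\gamma)^*\ \text{ a.e., for all }\gamma\}.$$
This algebra contains the constant functions $u_\gamma=\pi(\gamma)$. Set $E(x)(b)=\langle x(b)\Omega,\Omega\rangle$. Then $E(u_\gamma)=\tau(\gamma)$, and $E$ is equivariant because
$$E(u_\gamma xu_\gamma^*)(b)=\langle x(b)\rho(\gamma)\Omega,\rho(\gamma)\Omega\rangle=E(x)(\gamma^{-1}b).$$

If $E(M)\neq\mathbb C1$, Lemma 6.3 shows that $\tau-c\delta$ is positive definite for some $c>0$. Extremality would give $\tau=\delta$. So $E(M)=\mathbb C1$.

For $x\in B(\mathcal H)$, let $\Theta(x)$ be the weak-$*$ limit, along a fixed free ultrafilter, of
$$b\mapsto\sum_\gamma\mu_N(b)(\gamma)\,\rho(\gamma)x\rho(\gamma)^*.$$
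By Lemma 6.1, $\Theta$ is a unital positive map into $M$. It commutes with $\operatorname{Ad}\pi$. Thus $E\circ\Theta$ is an $\operatorname{Ad}\pi$-invariant state on $B(\mathcal H)$.

By $(*)$, $\pi$ has a finite-dimensional subrepresentation. Since $\tau$ is extreme, $\pi(\Gamma)''$ is a factor. It is therefore a matrix algebra, and $\tau$ is its normalized trace. ∎

We now drop the assumption on types.

**Proposition 6.6.** *Let $\Gamma$ be any lattice, $\pi$ a weakly mixing representation, and $\varphi$ a state on $C^*_\pi(\Gamma)$. Then the closed convex hull $\mathcal C$ of the conjugates of $\varphi$ contains $\delta$.*

*Proof.* Let $\Gamma_0$ be the type-preserving subgroup. It has finite index, so it is a lattice and $\pi|_{\Gamma_0}$ is weakly mixing. By Proposition 6.4, some $\psi\in\mathcal C$ restricts to a trace on $\Gamma_0$.

The tracial states of $C^*_\pi(\Gamma_0)$ form a closed face of the set of traces of $\Gamma_0$. By Proposition 6.5 and $(*)$, the only possible extreme point of this face is $\delta$. Hence $\psi|_{\Gamma_0}=\delta$.

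In the GNS representation of $\psi$, the translates of the cyclic vector by any one coset of $\Gamma_0$ are orthonormal. By Bessel's inequality, $\psi\in\ell^2(\Gamma)$.

By Lemma 4.2, centralizers of nontrivial elements have infinite index. By B. H. Neumann's lemma, finitely many cosets of such subgroups cannot cover $\Gamma$. So there are $g_N\in\Gamma$ such that $g_N\gamma g_N^{-1}\to\infty$ for every $\gamma\neq1$. The corresponding conjugates of $\psi$ converge to $\delta$. ∎

### Conclusion

**Proof of Theorem A.** (1) Suppose $\Lambda$ has infinite index. Then $\ell^2(\Gamma/\Lambda)$ is weakly mixing, since an invariant projection has constant diagonal and so has trace $0$ or $\infty$. Apply Proposition 6.6 to the state $1_\Lambda$. If every conjugate of $\Lambda$ meets $P$, then $\sum_{\gamma\in P}\psi(\gamma)\ge1$ for all $\psi\in\mathcal C$. This fails for $\psi=\delta$.

The subgroups all of whose conjugates meet $P$ form a closed subset of the compact space of subgroups of $\Gamma$. Since $\Gamma$ is finitely generated, subgroups of finite index are isolated in that space. So this subset is finite.

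(2) Let $\Gamma$ act ergodically on $(Y,\mu)$, preserving $\mu$, with no conull finite orbit. Then almost every orbit is infinite. The representation $\int^\oplus\ell^2(\Gamma y)\,d\mu(y)$ is a direct integral of weakly mixing representations, so it is weakly mixing. The trace $\gamma\mapsto\mu(\operatorname{Fix}\gamma)$ is one of its vector states. By Proposition 6.6 it equals $\delta$, so the action is essentially free.

For a minimal compact action, suppose $\gamma\ne1$ fixes a nonempty open set pointwise. Finitely many translates of this set cover the space. So every stabilizer meets one fixed finite set of conjugates of $\gamma$. By (1), orbits are finite, and hence the space is finite.

(3) Let $\tau$ be a character. If its GNS representation is weakly mixing, Proposition 6.6 gives $\tau=\delta$. Otherwise the factor it generates is a matrix algebra, and $\tau$ is the normalized trace.

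(4) By Proposition 6.6, $\delta$ is a state on $C^*_\pi(\Gamma)$ and is its only tracial state. In particular there is a natural surjection $C^*_\pi(\Gamma)\to C^*_r(\Gamma)$.

Let $I$ be a proper closed ideal, and choose a state vanishing on $I$. All its conjugates vanish on $I$, and so $\delta$ does too. Thus $I$ lies in the kernel of this surjection, which is therefore the unique maximal ideal. ∎

**Proof of the Corollary.** A simple lattice is infinite and finitely generated. It has no proper subgroup of finite index. By Malcev's theorem on residual finiteness of finitely generated linear groups, its finite-dimensional representations are trivial. Now apply Theorem A. ∎
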